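# Sets avoiding distance one have density at most $2.447^{-n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all large $n$, a measurable subset of $\mathbb R^n$ with no two points at distance $1$ has upper density at most $2.447^{-n}$. This settles the conjecture $m_1(\mathbb R^n)<2^{-n}$ in all sufficiently high dimensions and improves Davies's bound $(2+o(1))^{-n}$. With Davies's transfer theorem it gives $\chi(\mathbb R^n)\ge 2.447^n$, against the known upper bound $(2.598\ldots+o(1))^n$. Our general bound matches that upper bound unless kissing numbers exceed their classical lower bound by an exponential factor. The sharp analytic input is a Blaschke–Santaló inequality for couplings that pass through a noisy Gaussian pair, which we prove by the doubling argument of Nakamura and Tsuji.

## 1. Introduction

A set $A\subset\mathbb R^n$ *avoids distance 1* if $|x-y|\ne1$ for all $x,y\in A$. Let $m_1(\mathbb R^n)$ be the supremum of the upper densities
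$$\limsup_{L\to\infty}\frac{|A\cap[-L,L]^n|}{(2L)^n}$$
of measurable sets avoiding distance 1. The chromatic number $\chi(\mathbb R^n)$ is the least number of sets avoiding distance 1 that cover $\mathbb R^n$. Its measurable version satisfies $\chi_m(\mathbb R^n)\ge 1/m_1(\mathbb R^n)$.

### Previous results

Erdős conjectured that $m_1(\mathbb R^2)<1/4$, and this was proved by Ambrus, Csiszárik, Matolcsi, Varga and Zsámboki [1]. The $n$-dimensional conjecture
$$m_1(\mathbb R^n)<2^{-n}\qquad(n\ge2)\tag{1}$$
goes back to Moser and to Larman and Rogers [16]. Keleti, Matolcsi, de Oliveira Filho and Ruzsa [15] proved it for sets with block structure, that is, sets on which $|x-y|<1$ is an equivalence relation. Erdős also asked for the exponential growth rate of $\chi(\mathbb R^n)$.

Bounds of the form $m_1(\mathbb R^n)\le(c+o(1))^{-n}$ have developed as follows.

| Base $c$ | Source |
|---|---|
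| $1.207$ | Frankl and Wilson [12] |
| $1.239$ | Raigorodskii [21] |
| $1.268$ | Bachoc, Passuello and Thiery [3] |
| $\sqrt2$ | a consequence of the double-cap theorem of Ibiapina, Gomes, Pio, Belo and Ferreira [13] |
| $2$ | Davies [8] |
| $\mathbf{2.447}$ | this paper |

Davies [8, Theorem 1.1] also proved that $\chi(\mathbb R^n)=\chi_m(\mathbb R^n)$ for $n\ge4$, and that both equal $\chi(\mathbb Q^n)$ for $n\ge5$.

In the other direction, the Larman–Rogers bound $(3+o(1))^n$ was recently improved to
$$\frac1{m_1(\mathbb R^n)}\le\chi(\mathbb R^n)\le\Big(\frac{3\sqrt3}2+o(1)\Big)^n.\tag{2}$$
See [8] and [9]; the latter credits an earlier proof to I. Hoffman. Davies [8] conjectured that one of the two bases $2$ and $3\sqrt3/2$ is the truth, without saying which. (A further manuscript of Davies on density bounds is cited in [9]. I have not seen it, and I compare with the bounds in [8].)

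### New results

Let $M(n,\theta)$ be the largest number of unit vectors in $\mathbb R^n$ with pairwise angles at least $\theta$. Put $\mathcal M(\theta)=\limsup_n M(n,\theta)^{1/n}$.

**Theorem 1.** *For every $\theta\in[\pi/3,\pi/2]$,*
$$\limsup_{n\to\infty}m_1(\mathbb R^n)^{1/n}\le\frac{\mathcal M(\theta)}{1+1/\sin(\theta/2)}.$$

The Chabauty–Shannon–Wyner bound [24] and the Kabatiansky–Levenshtein bound [14] state that, for $0<\theta\le\pi/2$,
$$\frac1{\sin\theta}\le\mathcal M(\theta)\le\frac{(1+\tau)^{1+\tau}}{\tau^\tau},\qquad \tau=\frac{1-\sin\theta}{2\sin\theta}.\tag{3}$$

**Corollary 2.**

*(a) For all large $n$, $m_1(\mathbb R^n)\le2.447^{-n}$. In particular, (1) holds for all large $n$.*

*(b) For all large $n$, $\chi(\mathbb R^n)=\chi(\mathbb Q^n)\ge2.447^n$. In particular, the base $2$ is not tight.*

*(c) If the kissing number $M(n,\pi/3)$ is $(2/\sqrt3+o(1))^n$, then $\chi(\mathbb R^n)^{1/n}$ and $m_1(\mathbb R^n)^{-1/n}$ both tend to $3\sqrt3/2$.*

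*Proof.* Take $\cos\theta=1/10$. Then $1+1/\sin(\theta/2)=1+\sqrt{20}/3>2.4907$. Also $\tau=0.0025189\ldots$, so (3) gives $\log\mathcal M(\theta)<0.0176$. Since $2.4907\,e^{-0.0176}>2.447$, part (a) follows. Part (b) follows from (a) and [8, Theorem 1.1]. For (c), take $\theta=\pi/3$ and use (2). ∎

Thus an exponential improvement of (2) would yield an exponential improvement of the classical lower bound for kissing numbers, in infinitely many dimensions. Theorem 1 and part (a) do not depend on [8]. We do not determine the exponent unconditionally, and we do not prove (1) in small dimensions.

### Method

Nakamura and Tsuji [19] proved that Gaussians saturate a large family of Blaschke–Santaló inequalities. Their key observation refines Lieb's doubling argument [17]: the function
$$v\mapsto f\Big(\frac{u+v}{\sqrt2}\Big)f\Big(\frac{u-v}{\sqrt2}\Big)$$
is even for every $u$. An inequality that requires symmetric inputs can therefore be iterated under self-convolution, and the central limit theorem reduces it to Gaussians. Courtade and Wang [7] gave an entropic form of this argument.

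In Section 2 we use this doubling to construct couplings. They achieve the sharp Santaló bound, up to a factor $\rho$, while depending on each other only through a pair of $\rho$-correlated Gaussian vectors.

Section 3 replaces the forbidden distance by a forbidden interval whose length is independent of $n$. Section 4 shows that couplings of this special form cannot jump across such an interval. Section 5 cuts the set into clusters, applies the Santaló bound to pairs of clusters, and finishes with a packing argument in the style of Blichfeldt [4] and Cohn and Zhao [5].

### Conventions

We write $\operatorname{vol}$ for Lebesgue measure on $\mathbb R^n$ normalized so that $\operatorname{vol}B(z,r)=r^n$. We put $\gamma=N(0,I_n/n)$.

Two standard Gaussian vectors are *$\rho$-correlated* if $W'=\rho W+\sqrt{1-\rho^2}\,\widetilde W$, where $\widetilde W$ is an independent copy of $W$. We use the same term for vectors with law $\gamma$. Put $T_tf(w)=\mathbb Ef(tw+\sqrt{1-t^2}\,\widetilde W)$.

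Nelson's theorem [20] says that $\|T_tf\|_{p'}\le\|f\|_p$ whenever $1<p\le p'$ and $t^2(p'-1)\le p-1$. In particular, for a $\rho$-correlated pair with $0<\rho<1$,
$$\mathbb E|f(W)g(W')|\le\|f\|_{1+\rho}\|g\|_{1+\rho}.\tag{4}$$

## 2. A Santaló inequality through a noisy Gaussian pair

In this section $n$ is fixed. Let $\mathcal C$ be the class of centered laws on $\mathbb R^n$ with bounded density and finite second moment. With $h$ denoting differential entropy, put
$$\mathsf v(\mu)=\int|x|^2\,d\mu,\qquad \mathsf a(\mu)=\sqrt{\frac n{2\pi e}}\;e^{h(\mu)/n}.$$
Gaussians maximize entropy at a given second moment, so $\mathsf a(\mu)^2\le\mathsf v(\mu)$. If $G\sim\gamma$ and $\Gamma$ is positive semidefinite, then the law of $\Gamma G$ has $\mathsf a=(\det\Gamma)^{1/n}$.

**Theorem 3.** *Let $\mu,\nu\in\mathcal C$, $0<\rho<1$ and $\eta>0$. There are a $\rho$-correlated Gaussian pair $(W,W')$ of some finite dimension and random vectors*
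$$X=F(W,\omega)\sim\mu,\qquad Y=F'(W',\omega')\sim\nu,$$
*with $\omega$, $\omega'$ and $(W,W')$ independent, such that*
$$\mathbb E\langle X,Y\rangle\ge\rho\,\mathsf a(\mu)\,\mathsf a(\nu)-\eta.$$

If one forgets the form of the coupling and lets $\rho\to1$, this is Fathi's entropic form of the functional Santaló inequality [10]. We will need the form of the coupling. The proof iterates the doubling along a binary tree and uses martingale convergence as in Arıkan's polarization argument [2]. A different martingale coupling appears in [6].

### Doubling

Let $\mu\in\mathcal C$ have density $f$, and let $X,X'$ be independent with law $\mu$. Put
$$U=\frac{X+X'}{\sqrt2},\qquad V=\frac{X-X'}{\sqrt2}.$$
Let $\mu^+$ be the law of $U$, and let $\mu_u^-$ be the law of $V$ given $U=u$.

The density of $\mu_u^-$ is proportional to $f(\frac{u+v}{\sqrt2})f(\frac{u-v}{\sqrt2})$. Hence **$\mu_u^-$ is even, and therefore centered**. It follows that $\mu^+\in\mathcal C$ and that $\mu_U^-\in\mathcal C$ almost surely. Since $(X,X')\mapsto(U,V)$ is orthogonal,
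$$2h(\mu)=h(\mu^+)+\mathbb Eh(\mu_U^-),\qquad 2\mathsf v(\mu)=\mathsf v(\mu^+)+\mathbb E\,\mathsf v(\mu_U^-).\tag{5}$$

**Lemma 4.** *Let $1\le p<2$ and $L\ge1$. There is $\tau>0$ with the following property. Suppose that $\mu\in\mathcal C$ and*
$$\mu\text{ is even},\qquad\mathsf v(\mu)\le L,\qquad h(\mu^+)-h(\mu)\le\tau.\tag{6}$$
*Then there are a positive semidefinite matrix $\Gamma$ and a coupling of $\xi\sim\mu$ with $G\sim\gamma$ such that*
$$\|\xi-\Gamma G\|_p<1/L,\qquad(\det\Gamma)^{1/n}>\mathsf a(\mu)-1/L.$$

*Proof.* Otherwise, take counterexamples $\mu^{(j)}$ with $\tau\to0$. Their second moments are bounded. After passing to a subsequence, they converge in the $p$-Wasserstein distance to an even law $\mu_*$ with finite second moment.

For an even law $\mu$, both $U$ and $V$ have law $\mu^+$. The relative entropy of the law of $(U,V)$ with respect to $\mu^+\otimes\mu^+$ is therefore $2h(\mu^+)-2h(\mu)$. By Pinsker's inequality and weak convergence, the pair $(U,V)$ built from $\mu_*$ has law $\mu_*^+\otimes\mu_*^+$.

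Since $X=(U+V)/\sqrt2$, this gives $\mu_*=(\mu_*^+)^+$. Iterating and applying the central limit theorem, we find that $\mu_*$ is the law of $\Gamma G$ for some positive semidefinite $\Gamma$.

Relative entropy with respect to the density proportional to $e^{-|x|}$ is weakly lower semicontinuous, and the first absolute moments converge. Hence $\limsup_j h(\mu^{(j)})\le h(\mu_*)$, that is, $\limsup_j\mathsf a(\mu^{(j)})\le(\det\Gamma)^{1/n}$. So $\mu^{(j)}$ is not a counterexample for large $j$. ∎

### Proof of Theorem 3

**A Markov chain of laws.** Put $\mu_0=\mu$. Given $\mu_k$, let $\mu_{k+1}=\mu_k^+$ with probability $1/2$. Otherwise draw $U\sim\mu_k^+$ and let $\mu_{k+1}=(\mu_k)_U^-$.

By (5), $\mathsf v(\mu_k)$ is a nonnegative martingale. For each $c>0$, the process $c\,\mathsf v(\mu_k)-h(\mu_k)$ is a martingale bounded below. Hence $h(\mu_k)$ converges almost surely to an integrable limit $h_\infty$. Fatou's lemma gives $\mathbb Eh_\infty\ge h(\mu)-c\,\mathsf v(\mu)$ for every $c>0$. Thus
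$$\mathsf a(\mu_k)\to a_\infty\ \text{ almost surely},\qquad\mathbb E\log a_\infty\ge\log\mathsf a(\mu).\tag{7}$$

Fix $p=1+\rho$ and $L\ge1$, and call a law *good* if it satisfies (6). The law $\mu_k$ is even with probability at least $1-2^{-k}$. Also $\mathbb P(\mathsf v(\mu_k)>L)\le\mathsf v(\mu)/L$, and
$$\mathbb P\big(h(\mu_k^+)-h(\mu_k)>\tau\big)\le2\,\mathbb P\big(h(\mu_{k+1})-h(\mu_k)>\tau\big)\longrightarrow0.$$
Therefore
$$\limsup_{k\to\infty}\mathbb P(\mu_k\text{ is not good})\le\mathsf v(\mu)/L.\tag{8}$$
The same statements hold for the chain $(\nu_k)$ started at $\nu$. Write $b_\infty$ for the limit of $\mathsf a(\nu_k)$.

**A sampler.** We define a procedure of depth $k$ that turns $2^k$ independent $\gamma$-distributed inputs, together with private randomness, into a sample from a given $\lambda\in\mathcal C$.

At depth $0$ the input is a single vector $G$. If $\lambda$ is good, draw $\xi$ from its conditional law given $G$ in the coupling of Lemma 4. Otherwise draw $\xi\sim\lambda$ independently of $G$. These choices can be made measurably in $\lambda$: take $\Gamma$ from a countable dense set of positive definite matrices and select optimal couplings measurably [25, Corollary 5.22].

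At depth $k+1$, run the depth-$k$ procedure on the first half of the inputs to sample $U\sim\lambda^+$. Then run it on the second half to sample $V\sim\lambda_U^-$. Output $(U+V)/\sqrt2$, which has law $\lambda$.

Run this procedure for $\mu$ and for $\nu$, with independent private randomness. The inputs are $(G_w)$ and $(G'_w)$, indexed by $w\in\{+,-\}^k$, where the pairs $(G_w,G_w')$ are independent and each is $\rho$-correlated. The outputs have the form required by the theorem. Unrolling the recursion gives
$$X=2^{-k/2}\sum_w\xi_w,\qquad Y=2^{-k/2}\sum_w\zeta_w.$$

Order the indices $w$ as they are used. Given the joint past before $w$, the vectors $\xi_w$ and $\zeta_w$ are produced by the depth-$0$ rule from laws $\mu_w$ and $\nu_w$ determined by that past. For uniformly random $w$, the law $\mu_w$ is distributed as $\mu_k$, and $\nu_w$ is distributed as $\nu_k$.

All these laws are centered. So both sums are martingales for the joint filtration, and
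$$\mathbb E\langle X,Y\rangle=2^{-k}\sum_w\mathbb E\langle\xi_w,\zeta_w\rangle.\tag{9}$$

**One term of (9).** Condition on the past. If either law is not good, then $\xi_w$ and $\zeta_w$ are independent and centered, and the term is zero.

Suppose that both laws are good, with matrices $\Gamma$ and $\Gamma'$. Put $\phi=\mathbb E[\xi_w\mid G_w]$ and $\phi'=\mathbb E[\zeta_w\mid G_w']$, so that $\mathbb E\langle\xi_w,\zeta_w\rangle=\mathbb E\langle\phi,\phi'\rangle$. We have
$$\langle\phi,\phi'\rangle-\langle\Gamma G_w,\Gamma'G_w'\rangle=\langle\phi-\Gamma G_w,\phi'\rangle+\langle\Gamma G_w,\phi'-\Gamma'G_w'\rangle.$$
The two differences on the right have $L^p$ norm at most $1/L$. Also $\|\phi'\|_p\le\sqrt L$ and $\|\Gamma G_w\|_p\le2\sqrt L$. By (4) and the arithmetic–geometric mean inequality for the eigenvalues of $\Gamma\Gamma'$,
$$\mathbb E\langle\xi_w,\zeta_w\rangle\ge\frac\rho n\operatorname{tr}(\Gamma\Gamma')-\frac3{\sqrt L}\ge\rho\,(\det\Gamma\det\Gamma')^{1/n}-\frac3{\sqrt L}\ge\rho\,\mathsf a(\mu_w)\mathsf a(\nu_w)-\frac5{\sqrt L}.$$

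**Conclusion.** For uniformly random $w$, put $\alpha=\mathsf a(\mu_w)\mathbf 1_{\{\mu_w\text{ good}\}}$ and $\beta=\mathsf a(\nu_w)\mathbf 1_{\{\nu_w\text{ good}\}}$. We have shown that
$$\mathbb E\langle X,Y\rangle\ge\rho\,\mathbb E[\alpha\beta]-5/\sqrt L.$$

Let $L\to\infty$, with $k=k(L)$ growing fast enough. By (7) and (8), $\alpha\to a_\infty$ and $\beta\to b_\infty$ in law. Along a subsequence, $(\alpha,\beta)$ converges in law to some coupling of $a_\infty$ and $b_\infty$. Nonnegativity and Jensen's inequality give
$$\liminf\mathbb E[\alpha\beta]\ge\mathbb E[a_\infty b_\infty]\ge\exp\big(\mathbb E\log a_\infty+\mathbb E\log b_\infty\big)\ge\mathsf a(\mu)\mathsf a(\nu).\qquad∎$$

## 3. From one forbidden distance to an interval

From now on $n=3N$. For a compact set $A$ of positive volume, let $\varphi_A(r)$ be the probability that $x+r\omega\in A$. Here $x$ is uniform in $A$, and $\omega$ is an independent uniform point of $S^{n-1}$.

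**Proposition 5.** *For every $C>0$ there is $\varepsilon\in(0,1/2]$ such that the following holds for all large $n$. If $A\subset\mathbb R^n$ is compact, has positive volume and avoids distance 1, then $\varphi_A(r)\le e^{-Cn}$ whenever $|r^2-1|\le\varepsilon$.*

The idea of widening a forbidden value to an interval comes from Frankl and Rödl [11]. The conditioning in Lemma 7 is of the kind used by Razborov [23] and Raz [22].

On $\mathbb R^3$, let $S_r$ be the operator of averaging over spheres of radius $r$. Let $\pi_r$ be the symmetric measure on $\mathbb R^3\times\mathbb R^3$ with $\int f(x)g(y)\,d\pi_r=\langle f,S_rg\rangle$. The Fourier multiplier of $S_r$ is $\sin(r|\xi|)/(r|\xi|)$, and $|x\frac d{dx}\frac{\sin x}x|\le2$. Hence
$$\|S_r-S_{r'}\|_{L^2\to L^2}\le2|\log(r'/r)|.\tag{10}$$

**Lemma 6.** *Let $f,g\ge0$ be bounded, compactly supported Borel functions on $\mathbb R^3$, and let $L\ge1$. Put*
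$$E=\{(x,y):g(y)\le L\,S_rg(x),\ \ f(x)\le L\,S_rf(y)\}.$$
*Then*
$$\langle f,S_{r'}g\rangle\ge\int_Ef(x)g(y)\,d\pi_r-8L\,|\log(r'/r)|\,\langle f,S_rg\rangle.$$

*Proof.* For $i,j\in\mathbb Z$, put
$$f_{ij}=f\,\mathbf 1\{2^i\le f<2^{i+1},\ 2^j\le LS_rg\},\qquad g_{ij}=g\,\mathbf 1\{2^j\le g<2^{j+1},\ 2^i\le LS_rf\}.$$
Then
$$f(x)g(y)\mathbf 1_E(x,y)\le\sum_{i,j}f_{ij}(x)g_{ij}(y)\le f(x)g(y).$$
Pointwise, $\sum_{i,j}2^{j-i}f_{ij}^2\le4Lf\,S_rg$ and $\sum_{i,j}2^{i-j}g_{ij}^2\le4Lg\,S_rf$. Therefore
$$\sum_{i,j}\|f_{ij}\|_2\|g_{ij}\|_2\le\frac12\sum_{i,j}\big(2^{j-i}\|f_{ij}\|_2^2+2^{i-j}\|g_{ij}\|_2^2\big)\le4L\langle f,S_rg\rangle.$$
Apply (10) to each pair $f_{ij},g_{ij}$ and sum. ∎

Write $\mathbb R^n=(\mathbb R^3)^N$. For $\mathbf r\in(0,\infty)^N$, put
$$S_{\mathbf r}=S_{r_1}\otimes\dots\otimes S_{r_N},\qquad p(\mathbf r)=\frac{\langle\mathbf 1_A,S_{\mathbf r}\mathbf 1_A\rangle}{|A|}\in[0,1].$$

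**Lemma 7.** *For every $C'>0$ there is $\delta_0>0$ with the following property. If $p(\mathbf r)\ge e^{-C'N}$, then for all but at most $N/8$ indices $j$, replacing $r_j$ by any $r_j'$ with $|\log(r_j'/r_j)|\le\delta_0$ decreases $p$ by a factor of at most $2$.*

*Proof.* Let $(X,Y)$ have law proportional to $\mathbf 1_A(x)\mathbf 1_A(y)\prod_jd\pi_{r_j}(x_j,y_j)$. Let $S_{<j}$ and $S_{>j}$ denote the averaging operators acting on the indicated blocks. For $w=(x_{<j},y_{>j})$, define functions on $\mathbb R^3$ by
$$f_w=(S_{>j}\mathbf 1_A)(x_{<j},\,\cdot\,,y_{>j}),\qquad g_w=(S_{<j}\mathbf 1_A)(x_{<j},\,\cdot\,,y_{>j}).$$
These functions do not depend on $r_j$, and
$$|A|\,p(\mathbf r)=\int\langle f_w,S_{r_j}g_w\rangle\,dw.$$

Put $Z_j=(X_{<j},Y_{>j})$. The law of $(Z_j,X_j,Y_j)$ is proportional to $f_w(x_j)g_w(y_j)\,dw\,d\pi_{r_j}$. Define
$$Q_j=\frac{g_{Z_j}(Y_j)}{S_{r_j}g_{Z_j}(X_j)},\qquad Q_j'=\frac{f_{Z_j}(X_j)}{S_{r_j}f_{Z_j}(Y_j)}.$$
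Both are almost surely positive and finite.

Given $(Z_j,X_j)$, the variable $Q_j$ is the density of $Y_j$ with respect to the uniform law on its sphere. Thus $\mathbb E[1/Q_j]\le1$, and so $\mathbb E\log_+(1/Q_j)\le1$.

The denominator of $Q_j$ is the numerator of $Q_{j+1}$, and the numerator of $Q_1$ is $\mathbf 1_A(Y)=1$. Hence $\prod_jQ_j=1/S_{\mathbf r}\mathbf 1_A(X)$. The density of $X$ is $\mathbf 1_AS_{\mathbf r}\mathbf 1_A/(|A|\,p(\mathbf r))$, so this product has expectation at most $1/p(\mathbf r)$. Jensen's inequality now gives
$$\sum_j\mathbb E\log_+Q_j\le(C'+1)N.$$
Telescoping in the opposite order gives the same bound for $Q_j'$.

It follows that, for all but at most $N/8$ indices,
$$\mathbb E\log_+Q_j+\mathbb E\log_+Q_j'\le16(C'+1).$$
Put $L=e^{64(C'+1)}$. For these indices, Markov's inequality gives $\mathbb P(Q_j\le L,\ Q_j'\le L)\ge3/4$. Integrating Lemma 6 over $w$ gives $p(\mathbf r')\ge(3/4-8L\delta_0)\,p(\mathbf r)$. Take $\delta_0=1/(32L)$. ∎

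*Proof of Proposition 5.* Conditioning on the norms of the blocks of $\omega$ gives
$$\varphi_A(r)=\mathbb E\,p(r|\omega_1|,\dots,r|\omega_N|).$$

Let $0<c<1$, and let $\Pi$ be a coordinate projection of rank $k\ge n/2$. Comparing $\omega$ with a uniform point of the unit ball $B^n$, and using $B^k\times B^{n-k}\subset\sqrt2B^n$, we get
$$\mathbb P(|\Pi\omega|^2\le c)\le\frac{|\sqrt cB^k\times B^{n-k}|}{|B^n|}\le c^{n/4}2^{n/2}.$$
By a union bound, the probability that at least $N/2$ blocks have $|\omega_j|^2<c/N$ is at most $2^nc^{n/4}$. Choose $c=c(C)$ so that this is at most $e^{-Cn}/2$.

Suppose that $\varphi_A(r)>e^{-Cn}$ and $|r^2-1|\le\varepsilon$. Then there is a vector $\mathbf r$ with $\sum_jr_j^2=r^2$ and $p(\mathbf r)\ge e^{-Cn}/2$, for which at least $N/2$ indices satisfy $r_j^2\ge cr^2/N$. Call these indices *long*.

Take $\delta_0$ from Lemma 7 with $C'=3C+1$. Adding $(1-r^2)/\lceil N/4\rceil$ to $r_j^2$ at a long index is a relative change of at most $8\varepsilon/c$. Choose $\varepsilon$ so small that this changes $\log r_j$ by at most $\delta_0$.

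Make this change at $\lceil N/4\rceil$ distinct long indices, one at a time, each time at an index allowed by Lemma 7 for the current vector. This is possible for large $N$. Indeed, $p$ stays above $2^{-1-\lceil N/4\rceil}e^{-Cn}\ge e^{-C'N}$, and $N/2-N/8>\lceil N/4\rceil$.

The final vector $\mathbf r'$ has $\sum_j(r_j')^2=1$ and $p(\mathbf r')>0$. So $A$ contains two points at distance 1, a contradiction. ∎

**Corollary 8.** *Let $R\ge1$ and $\eta>0$. There is $\varepsilon\in(0,1/2]$ such that the following holds for all large $n$. Let $A\subset B(0,R)$ be compact, avoid distance 1, and satisfy $\operatorname{vol}A\ge1$. Then there are a Borel set $A'\subset A$, a finite set $P\subset A$ and a Borel map $q:A'\to P$ such that*
$$\operatorname{vol}A'\ge\tfrac12\operatorname{vol}A,\qquad|P|\le(1+4R/\eta)^n,\qquad|q(x)-x|\le\eta,$$
*and*
$$\big||x-y|^2-1\big|\ge\varepsilon\quad\text{for all }x,y\in P.\tag{11}$$

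*Proof.* Partition $A$ into at most $T=(1+4R/\eta)^n$ Borel cells of diameter at most $\eta$. Let $A'$ be the union of the cells of volume at least $\operatorname{vol}(A)/(2T)$. Choose an independent uniform point in each of these cells. Let $P$ be the set of chosen points, and let $q$ map each cell to its point.

By Proposition 5, the pairs in $A\times A$ violating the inequality in (11) have $(\operatorname{vol}\otimes\operatorname{vol})$-measure at most $2^ne^{-Cn}\operatorname{vol}A$. The expected number of violating pairs in $P$ is therefore at most $4T^22^ne^{-Cn}$. This is less than $1$ for a suitable $C=C(R,\eta)$. ∎

## 4. Types and their stability under Gaussian noise

Let $R\ge1$ and $\varepsilon\le1/2$, and let $P\subset B(0,R)$ be a finite set satisfying (11). Put
$$\Delta(x,y)=|x-y|^2-1=\langle\psi(x),\psi^*(y)\rangle,$$
where $\psi(x)=(x,|x|^2,1)$ and $\psi^*(y)=(-2y,1,|y|^2-1)$. On $P$, both vectors have norm at most $D:=3R^2$. Thus $\varepsilon\le|\Delta|\le D^2$ on $P\times P$.

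For a law $\lambda$ on $P$ and a function $s:P\to\{\pm1\}$, put
$$\operatorname{err}(\lambda,s)=\max_{y\in P}\lambda\{x:\operatorname{sgn}\Delta(x,y)\ne s(y)\}.$$
We say that $\lambda$ *has type $s$* if $\operatorname{err}(\lambda,s)\le\alpha:=\varepsilon/(20D^2)$. We say that $\lambda$ is *$\kappa$-decided*, with type $s$, if $\operatorname{err}(\lambda,s)\le e^{-\kappa n}$. For fixed $\kappa>0$ and large $n$, the second condition implies the first.

These notions are modelled on the good sets of Malliaris and Shelah [18]. The proof of Lemma 10 is a form of the perceptron argument.

**Lemma 9.** *Fix $s,s':P\to\{\pm1\}$. The integral $\iint\Delta\,d\lambda\,d\lambda'$ is nonzero and has the same sign for all laws $\lambda$ of type $s$ and $\lambda'$ of type $s'$.*

*Proof.* Fix one such pair, and let $X\sim\lambda$ and $Y\sim\lambda'$ be independent. The sign of $\Delta(X,Y)$ equals $s(Y)$ with probability at least $1-\alpha$. It also equals $s'(X)$ with probability at least $1-\alpha$.

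So the independent signs $s(Y)$ and $s'(X)$ agree with probability at least $1-2\alpha$. Hence $s(Y)$ equals some constant $\sigma$ with probability at least $1-2\alpha$, and
$$\mathbb P(\operatorname{sgn}\Delta(X,Y)=\sigma)\ge1-3\alpha.$$

This probability is within $\alpha$ of $\lambda'\{s=\sigma\}$, which does not involve $\lambda$. Replacing $\lambda$ by another law of type $s$ therefore changes it by at most $2\alpha$. The same holds for $\lambda'$. For every pair of laws of the given types, the probability is thus at least $1-7\alpha$, and
$$\sigma\,\mathbb E\Delta\ge\varepsilon(1-7\alpha)-7\alpha D^2>0.\qquad∎$$

**Lemma 10.** *Let $E\subset\mathbb R^n$ be a Borel set of finite positive volume, and let $q:E\to P$ be Borel. Let $\eta>0$ and $\kappa=\eta\varepsilon^2/D^4$. There is a Borel set $K\subset E$ with $\operatorname{vol}K\ge e^{-\eta n}\operatorname{vol}E$ such that the image under $q$ of the uniform law on $K$ is $\kappa$-decided.*

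*Proof.* We maintain a set $K$ and a ball $B(c,r)\supset\psi(q(K))$, starting from $E$ and $B(0,D)$.

If the current law is not $\kappa$-decided, there is $y\in P$ for which both signs of $\Delta(q(\cdot),y)$ occupy more than an $e^{-\kappa n}$ fraction of $K$. Choose $\sigma\in\{\pm1\}$ with $\sigma\langle c,\psi^*(y)\rangle\le0$, and keep the part of $K$ where the sign is $\sigma$.

Put $u=\sigma\psi^*(y)/|\psi^*(y)|$. On the part we keep, $\langle\psi(q(x))-c,u\rangle\ge\varepsilon/D$. Hence
$$|\psi(q(x))-c-(\varepsilon/D)u|^2\le r^2-\varepsilon^2/D^2.$$
The squared radius drops by $\varepsilon^2/D^2$ at each step. So there are at most $D^4/\varepsilon^2$ steps, which gives the volume bound. ∎

The next lemma is the reason we need the special couplings of Theorem 3.

**Lemma 11.** *Fix $R,\varepsilon,H,\kappa$ and $t_*\in(0,1)$, and suppose that $|P|\le e^{Hn}$. Let $(W_0,W)$ be a $t_*$-correlated Gaussian pair of any finite dimension. Let $\xi$ be a $P$-valued random variable that is conditionally independent of $W_0$ given $W$. Suppose that the law of $\xi$ is $\kappa$-decided, with type $s$.*

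*Then, with probability $1-o(1)$, the conditional law of $\xi$ given $W_0$ has type $s$. The term $o(1)$ depends only on $n$ and the fixed parameters.*

*Proof.* Put
$$b_y(w)=\mathbb P\big(\operatorname{sgn}\Delta(\xi,y)\ne s(y)\mid W=w\big),\qquad\beta(t)=\Big\|\max_{y\in P}T_tb_y\Big\|_2.$$
The conditional law given $W_0=w$ has error $\max_yT_{t_*}b_y(w)$. It is therefore enough to show that $\beta(t_*)=o(1)$. The operators $T_t$ form a multiplicative semigroup of positive contractions, so $\beta$ is nondecreasing on $[0,1]$.

*Small $t$.* Choose $t_0\in(0,t_*]$ so that $p'=1+t_0^{-2}$ is at least $4H/\kappa$. By Nelson's theorem,
$$\beta(t_0)\le|P|^{1/p'}\max_y\|T_{t_0}b_y\|_{p'}\le e^{\kappa n/4}\max_y\|b_y\|_2\le e^{-\kappa n/4}.$$

*Continuation.* Put $d=\frac12\min(t_0,1-t_*)$ and $d'=d\,(\varepsilon/(4D^2))^3$. We claim that, for $t\in[t_0,t_*]$ and $\Lambda>0$,
$$\beta(t)\le e^{-\Lambda D^2}\quad\Longrightarrow\quad\beta(t+d')\le2e^{-\Lambda\varepsilon/2}.\tag{12}$$
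At most $\lceil1/d'\rceil$ applications of (12) then show that $\beta(t_*)$ is exponentially small in $n$.

To prove (12), put
$$F_y(w)=\mathbb E\big[e^{-\Lambda s(y)\Delta(\xi,y)}\mid W=w\big].$$
Then
$$e^{\Lambda\varepsilon}b_y\le F_y\le1+e^{\Lambda D^2}b_y.\tag{13}$$

For complex $z$ with $|z|<1$, let $T_z$ multiply the $k$th Hermite component by $z^k$. Put
$$\mathcal N(z)=\Big\|\max_y|T_zF_y|\Big\|_2.$$
This is the norm of a holomorphic function with values in a Banach space, so $\log\mathcal N$ is subharmonic. By (13) and the hypothesis of (12), $\mathcal N\le2$ on $[0,t]$.

For a bound on the whole disc, use the Hilbert space vectors $\operatorname{Exp}(v)=\bigoplus_{k\ge0}v^{\otimes k}/\sqrt{k!}$. They satisfy $\langle\operatorname{Exp}v,\operatorname{Exp}v'\rangle=e^{\langle v,v'\rangle}$. We have $F_y(w)=\langle\Psi(w),\Psi_y^*\rangle$, where
$$\Psi(w)=\mathbb E\big[\operatorname{Exp}(\sqrt\Lambda\,\psi(\xi))\mid W=w\big],\qquad\Psi_y^*=\operatorname{Exp}\big(-s(y)\sqrt\Lambda\,\psi^*(y)\big).$$
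Both vectors have norm at most $e^{\Lambda D^2/2}$. Since $T_z$ is a contraction on Hilbert-valued $L^2$, we get $\mathcal N(z)\le e^{\Lambda D^2}$ for $|z|<1$.

Now consider the disc $|z-t|<d$ slit along $[t-d,t]$. On this domain take the harmonic function
$$\log2+2\Lambda D^2\operatorname{Re}\Big(\frac{z-t}d\Big)^{1/3},$$
using the principal branch. Its boundary values are at least $\log2$ on the slit. They are at least $\Lambda D^2$ on the circle, because $\cos(\pi/3)=1/2$. By the maximum principle, it dominates $\log\mathcal N$.

At $z=t+d'$ this gives $\mathcal N(t+d')\le2e^{\Lambda\varepsilon/2}$. The left inequality in (13) now yields (12). ∎

## 5. Proof of Theorem 1

Fix $\theta\in[\pi/3,\pi/2]$. Let $\eta>0$ be smaller than a suitable absolute constant, and put $R=1/\eta$. Below, $C_1$, $C_2$ and the constants in $O(\eta)$ are absolute. The dimension $n$ is divisible by $3$ and is sufficiently large in terms of $\eta$.

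**Proposition 12.** *Let $A\subset B(0,R)$ be a compact set avoiding distance 1, with $\operatorname{vol}A=(\delta R)^n$. Then*
$$\delta\le(1+O(\eta))\max\Big\{\frac{M(n,\theta)^{1/n}}{1+1/\sin(\theta/2)},\ \frac1{1+\sqrt3}\Big\}.$$

*Deduction of Theorem 1.* Given a dimension $d$, put $n=3\lfloor d/3\rfloor$. Average a set avoiding distance 1 in $\mathbb R^d$ over translates of the $n$-dimensional ball $B(0,R)\times\{0\}$. By Fubini's theorem and inner regularity, $m_1(\mathbb R^d)$ is at most the supremum of $\delta^n$ over the sets in Proposition 12. By (3),
$$\frac{\mathcal M(\theta)}{1+1/\sin(\theta/2)}\ge\frac1{\sin\theta+2\cos(\theta/2)}\ge\frac1{1+\sqrt3}.$$
Let $d\to\infty$ and then $\eta\to0$. ∎

It remains to prove Proposition 12. We may assume $\delta\ge1/3$, so that $\operatorname{vol}A\ge1$. Take $\varepsilon,A',P,q$ from Corollary 8 and $\kappa$ from Lemma 10. Put $\rho=1-\eta$ and $t_*=\sqrt\rho$.

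### Step 1. Clusters

Put $r_0=(1-2\eta)/\sqrt2$ and
$$V(E)=\max_z\operatorname{vol}(E\cap B(z,r_0)).$$
Start with $A_1=A'$. As long as $\operatorname{vol}A_i\ge\frac14\operatorname{vol}A$, choose a ball attaining $V(A_i)$ and apply Lemma 10 to its intersection with $A_i$. This gives a *cluster* $K_i$ with
$$e^{-\eta n}V(A_i)\le\operatorname{vol}K_i\le V(A_i).$$
Then put $A_{i+1}=A_i\setminus K_i$.

Averaging over $z\in B(0,R+1)$ shows that, at each step,
$$1\ge V(A_i)\ge\frac14\Big(\frac{\delta Rr_0}{R+1}\Big)^n\ge5^{-n}.$$
So the process stops. The clusters are disjoint, and their total volume is at least $\frac14\operatorname{vol}A$.

Let $X_i$ be uniform on $K_i$. Put $u_i=\mathbb EX_i$ and $v_i=\mathbb E|X_i-u_i|^2\le r_0^2$. Sort the values $V(A_i)$ into at most $3n$ dyadic ranges, and sort the values $v_i$ into at most $1/\eta$ intervals of length $\eta$. By pigeonholing, we obtain $a\in[1/5,1]$, $v\in[0,1/2)$ and an index set $I$ such that
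$$\tfrac12a^n<V(A_i)\le a^n,\qquad v\le v_i\le v+\eta\qquad(i\in I),$$
and
$$|I|\,a^n\ge\frac\eta{12n}(\delta R)^n.\tag{14}$$

From now on all indices lie in $I$. Put
$$b^2=\tfrac12-v.$$
Let $\mu_i$ be the law of $X_i-u_i$. Stirling's formula gives
$$\mathsf a(\mu_i)=(1-o(1))(\operatorname{vol}K_i)^{1/n}\ge a-2\eta.\tag{15}$$

The greedy choice prevents the centers from accumulating:
$$\#\{i:|u_i-z|^2\le b^2-4\eta\}\le e^{2\eta n}\qquad\text{for every }z\in\mathbb R^n.\tag{16}$$
Indeed, each index counted here has $\mathbb E|X_i-z|^2\le\frac12-3\eta\le r_0^2-\eta$. By Markov's inequality,
$$\operatorname{vol}(K_i\cap B(z,r_0))\ge\eta\operatorname{vol}K_i\ge\tfrac12\eta e^{-\eta n}a^n.$$
These sets are disjoint and lie in $A_{\min I}\cap B(z,r_0)$, which has volume at most $a^n$. This proves (16).

### Step 2. The Santaló bound for near clusters

The law of $q(X_i)$ is $\kappa$-decided, with some type $s_i$. Call $i$ and $j$ *near* if the sign in Lemma 9 for the types $s_i,s_j$ is negative. Otherwise call them *far*.

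Every index is near itself. To see this, let $X_i'$ be an independent copy of $X_i$. Then $\|q(X_i)-q(X_i')\|_2\le\sqrt2r_0+2\eta=1$, so the sign cannot be positive.

We claim that
$$i,j\text{ near}\quad\Longrightarrow\quad|u_i-u_j|^2\le2(b^2-a^2)+C_1\eta.\tag{17}$$

Apply Theorem 3 to $\mu_i$ and the reflection of $\mu_j$ in the origin. By (15), we obtain $X$ uniform on $K_i$ and $Y$ uniform on $K_j$, coupled through a $\rho$-correlated pair $(W,W')$, with
$$\mathbb E\langle X-u_i,Y-u_j\rangle\le-a^2+O(\eta).$$
Therefore
$$\mathbb E|X-Y|^2\ge|u_i-u_j|^2+2v+2a^2-O(\eta).\tag{18}$$

Realize the Gaussian pair as
$$W=t_*W_0+\sqrt{1-\rho}\,W_1,\qquad W'=t_*W_0+\sqrt{1-\rho}\,W_2,$$
with $W_0,W_1,W_2$ independent. Given $W_0$, the vectors $q(X)$ and $q(Y)$ are independent. By Lemma 11, their conditional laws have types $s_i$ and $s_j$ with probability $1-o(1)$. On this event Lemma 9 gives
$$\mathbb E\big[|q(X)-q(Y)|^2\mid W_0\big]<1.$$

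Also $|X-Y|\le5$ always, since each cluster has diameter at most $2r_0$ and near clusters contain points within distance $1+2\eta$. Hence $\mathbb E|X-Y|^2\le1+O(\eta)$. Together with (18), this proves (17).

Taking $j=i$ in (17), we get
$$b^2\ge a^2-O(\eta).\tag{19}$$

### Step 3. Many clusters seen from one point

Fix $c\in[0,1/2]$, to be chosen in Step 4.

For each $i$, Theorem 3 applied to $\mu_i$ and $\gamma$ gives a coupling of $X_i$ with $G\sim\gamma$ such that $\mathbb E\langle X_i-u_i,G\rangle\ge a-O(\eta)$. Put $G_0=t_*G+\sqrt{1-\rho}\,\widetilde G$, where $\widetilde G\sim\gamma$ is independent of $(X_i,G)$. The same lower bound holds with $G_0$ in place of $G$. Expanding the square, we obtain for every $\ell\in[0,3]$
$$\mathbb E|q(X_i)-u_i-\ell G_0|^2\le(\ell-a)^2+v-a^2+C_2\eta.\tag{20}$$

Define $\ell\in(a,3)$ by
$$(1-c)(\ell-a)^2=a^2+b^2-(C_2+2)\eta.\tag{21}$$
Let $\lambda_{i,g}$ be the conditional law of $q(X_i)$ given $G_0=g$. Write its mean as $u_i+\ell g+y_i(g)$, and let $\sigma_i^2(g)$ be the trace of its covariance.

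The left side of (20) equals $\mathbb E[|y_i(G_0)|^2+\sigma_i^2(G_0)]$. The conditional mean minimizes mean square error, so (20) with $a$ in place of $\ell$ gives $\mathbb E\sigma_i^2(G_0)\le v-a^2+C_2\eta$. Combining these two bounds with weights $1-c$ and $c$,
$$\mathbb E\big[(1-c)|y_i(G_0)|^2+\sigma_i^2(G_0)\big]\le(1-c)(\ell-a)^2+v-a^2+C_2\eta=\tfrac12-2\eta.$$

Let $\Omega_i$ be the set of $g$ such that $1-\eta\le|g|\le2$, the law $\lambda_{i,g}$ has type $s_i$, and
$$(1-c)|y_i(g)|^2+\sigma_i^2(g)\le\tfrac12-\eta.\tag{22}$$
By Markov's inequality, (22) holds with probability at least $2\eta$. The other two conditions hold with probability $1-o(1)$, by the law of large numbers and Lemma 11. Thus $\gamma(\Omega_i)\ge\eta$.

The unit ball has Lebesgue measure at most $(2\pi e/n)^{n/2}$. So the density of $\gamma$ with respect to $\operatorname{vol}$ is at most $e^{n(1-|g|^2)/2}$, which is at most $e^{\eta n}$ on $\Omega_i$. Hence $\operatorname{vol}\Omega_i\ge\eta e^{-\eta n}$.

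All the sets $u_i+\ell\Omega_i$ lie in $B(0,R+6)$. By averaging and (14), there is a point $z$ for which $J=\{i:z\in u_i+\ell\Omega_i\}$ satisfies
$$|J|\ge\frac{|I|\,\ell^n\eta e^{-\eta n}}{(R+6)^n}\ge\Big(\frac{\delta\ell}a\Big)^ne^{-8\eta n}.\tag{23}$$

For $i\in J$, write $z=u_i+\ell g_i$, and put $y_i=y_i(g_i)$ and $\sigma_i=\sigma_i(g_i)$. The law $\lambda_{i,g_i}$ has type $s_i$ and mean $z+y_i$. By (22), $|y_i|\le1$.

If $i,j\in J$ are far, Lemma 9 gives $|y_i-y_j|^2+\sigma_i^2+\sigma_j^2>1$. Combining this with (22),
$$i,j\in J\text{ far}\quad\Longrightarrow\quad2\langle y_i,y_j\rangle<c\,(|y_i|^2+|y_j|^2)-2\eta.\tag{24}$$

### Step 4. Counting

**Case 1: $2(b^2-a^2)+C_1\eta\le b^2-4\eta$.** Take $c=\cos\theta$.

By (16) and (17), each index is near at most $e^{2\eta n}$ indices, including itself. So $J$ contains at least $|J|e^{-2\eta n}$ pairwise far indices. Split them into $\lceil1/\eta\rceil$ classes, in each of which $|y_i|$ varies by at most $\eta$.

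For distinct $i,j$ in one class, (24) gives
$$2\langle y_i,y_j\rangle<2c|y_i||y_j|+c\eta^2-2\eta<2c|y_i||y_j|.$$
Thus $y_i$ and $y_j$ are nonzero and make an angle greater than $\theta$. Each class has at most $M(n,\theta)$ elements, and so $|J|\le e^{3\eta n}M(n,\theta)$.

By (19), (21) and $a\ge1/5$,
$$\frac\ell a\ge1+\sqrt{\frac2{1-\cos\theta}}-O(\eta)=1+\frac1{\sin(\theta/2)}-O(\eta).$$
Now (23) gives
$$\delta\le(1+O(\eta))\,\frac{M(n,\theta)^{1/n}}{1+1/\sin(\theta/2)}.$$

**Case 2: $2(b^2-a^2)+C_1\eta>b^2-4\eta$.** Take $c=0$.

Here $b^2\ge2a^2-O(\eta)$, so (21) gives
$$\ell/a\ge1+\sqrt3-O(\eta).$$

Suppose that $k$ indices in $J$ are pairwise far. By (24), $0\le|\sum y_i|^2\le k-k(k-1)\eta$, so $k\le1+1/\eta$.

Call a set of $101$ pairwise near indices a *clique*. By Ramsey's theorem, there is $N_0=N_0(\eta)$ such that any $N_0$ indices in $J$ contain a clique. If $|J|\ge N_0$, double counting shows that $J$ contains at least $\binom{|J|}{101}\big/\binom{N_0}{101}$ cliques.

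On the other hand, consider $k$ points with pairwise squared distances at most $d^2$. Their mean squared distance from their centroid is at most $\frac{k-1}{2k}d^2$. So one of them has squared distance at most $\frac k{2(k-1)}d^2$ from the centroid of the other $k-1$.

By (17), every clique therefore has a member whose center is within squared distance
$$1.01\,\big(b^2-a^2+\tfrac12C_1\eta\big)\le b^2-4\eta$$
of the centroid of the other $100$ centers. The inequality uses $b^2\le1/2$, $a^2\ge1/25$ and the smallness of $\eta$. By (16), $J$ contains at most $|J|^{100}e^{2\eta n}$ cliques.

Comparing the two counts gives $|J|\le e^{3\eta n}$ for large $n$. This also holds trivially if $|J|<N_0$. Now (23) gives
$$\delta\le\frac{1+O(\eta)}{1+\sqrt3}.$$

This proves Proposition 12, and with it Theorem 1. ∎
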